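\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\Alg}{\mathfrak{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\BH}{\Box_{\Hp}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\ti}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\op}{\mathrm{op}}
\newcommand{\step}[1]{\vskip.5em\noindent\textbf{#1}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
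\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Critical wave maps on hyperbolic space]{Critical wave maps on hyperbolic space\\ in dimensions $d=2,3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wave maps from $\R\times\Hp^d$, $d=2,3$, into a closed manifold are globally smooth and scatter if the data are small in the critical Sobolev space. For $d=2$ only the energy is assumed small. The theorem that Lawrie, Oh and Shahshahani proved for $d\ge4$ therefore holds for all $d\ge2$. Short times are treated with the flat null frame spaces in conformal charts. Long times are treated with a weighted Morawetz estimate for the difference between a solution and its translates along horospheres. We also show that large wave maps into $\Hp^2$ need not scatter, which disproves the soliton resolution conjecture of the same authors in the case of constant boundary values.
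\end{abstract}

\maketitle

\section{Introduction}

Give $\R\times\Hp^d$ the product Lorentzian metric, and write $\BH=-\p_t^2+\Delta_{\Hp^d}$. Let $\NN$ be a closed Riemannian manifold, isometrically embedded in $\R^N$ with second fundamental form $\sS$. A map $u:\R\times\Hp^d\to\NN$ is a wave map if $\BH u\perp T_u\NN$, that is, if
\begin{equation}\label{wm}
\BH u=\sS(u)(\nabla^\al u,\nabla_\al u).
\end{equation}
We consider smooth initial data $u[0]:=(u,\p_tu)|_{t=0}=(u_0,u_1)$ such that, for some $u_\infty\in\NN$,
\begin{equation}\label{data}
u_1(x)\in T_{u_0(x)}\NN,\qquad (u_0,u_1)=(u_\infty,0)\ \text{ outside a compact set}.
\end{equation}
Their size is measured in the spaces
\[
\HH^s:=H^{\frac d2+s}\times H^{\frac d2-1+s}(\Hp^d;\R^N),
\]
of which $\HH^0$ is the critical one. Lawrie, Oh and Shahshahani \cite{LOS} proved global regularity and scattering for data that are small in $\HH^0$ when $d\ge4$. Their proof rests on Strichartz estimates that fail in lower dimensions, and they single out $d=2$ as the case of greatest interest. Our main result settles the remaining dimensions.

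\begin{thm}\label{t:main}
Let $d\in\{2,3\}$. There is $\eps_0>0$ such that all data \eqref{data} with
\[
\eps:=\|(u_0-u_\infty,u_1)\|_{\HH^0}\le\eps_0
\]
give rise to a unique global smooth solution of \eqref{wm}. It satisfies
\[
\sup_{t\in\R}\|(u-u_\infty)[t]\|_{\HH^0}\les\eps,\qquad
\lim_{t\to\pm\infty}\|u(t)-u_\infty\|_{L^\infty}=0,
\]
and there are solutions $v_\pm$ of $\BH v_\pm=0$ with $\|(u-u_\infty-v_\pm)[t]\|_{\HH^0}\to0$ as $t\to\pm\infty$.
\end{thm}

For $d=2$ the spectral gap makes $\eps^2$ comparable to the energy. The threshold $\eps_0$ depends only on $d$ and $\NN$. The range $d\ge2$ cannot be enlarged, since traveling waves on $\Hp^1=\R$ do not decay.

It is natural to ask whether smallness is needed when the target is negatively curved. On $\R^{1+2}$ it is not. Conjecture~2 of \cite{LOS} asserts the same for maps $\R\times\Hp^2\to\Hp^2$: smooth data that agree outside a compact set with the equivariant harmonic map $\mathcal P_\lambda$, $\lambda\in[0,1)$, should yield a global solution that scatters to $\mathcal P_\lambda$. The map $\mathcal P_0$ is constant, and in this case the conjecture is false.

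\begin{thm}\label{t:large}
Let $d\ge2$, let the target be $\Hp^2$, and let $M>0$. There are smooth data \eqref{data} such that $\psi:=\operatorname{dist}(u,u_\infty)$ satisfies $\|\psi(t)\|_{L^\infty}\ge M$ for as long as the solution is smooth. If $d=2$, then also $\inf_t\|\psi(t)\|_{L^4}>0$.
\end{thm}

\begin{rem}
Finite energy free waves on $\Hp^2$ tend to zero in $L^4$ by the dispersive estimates of \cite{AP}. Hence Theorem~\ref{t:large} excludes scattering in the energy space as well as pointwise decay. Projecting the solution to a closed hyperbolic surface shows that Theorem~\ref{t:main} fails for large data even if $\NN$ is negatively curved.
\end{rem}

\begin{rem}
We do not decide the conjecture for $\lambda>0$, and we prove nothing about global regularity for large data.
\end{rem}

\subsection{Main ideas}

\subsubsection*{Short times}
The spacetime $\R\times\Hp^d$ is conformal to a wedge in Minkowski space. In the resulting charts, \eqref{wm} is the flat wave map equation with a smooth first order term added. We can therefore use the spaces of Tataru and Tao, together with Tao's renormalization. As in Tataru's work \cite{Tat05}, we estimate the difference of two solutions slightly below the critical regularity. All our local bounds come from this one linear estimate.

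\subsubsection*{The obstacle at long times}
The local theory loses a constant factor on each unit time interval. The losses could be summed if the largest critical norm of $u(t)$ on a unit ball were square integrable in $t$. This fails even for free waves, because a wave of frequency $2^k$ can stay concentrated near a geodesic for a time comparable to $k$. Such a wave has small angular width, and the null form should not see it. The difficulty is to make use of this for the nonlinear flow.

\subsubsection*{Horizontal differences}
Let $(x,y)$ be upper half-space coordinates, and let $\theta$ be the angle between a ray and the vertical. Along every geodesic, $\theta^{2\be}$ has bounded integral for each $\be>0$. For a wave, the weight $\theta^\be$ corresponds to the operator $y^\be|D_x|^\be$ combined with a loss of $\be$ derivatives. We express $|D_x|^\be$ through the differences $u(t,x+h,y)-u(t,x,y)$. These are differences of two exact solutions, so the local theory applies to them. A Morawetz identity with weight $y^{2\be}$ then bounds them in $L^2_t$, provided that the unweighted energy and Morawetz estimates hold for $u$ itself.

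In those two estimates we must bound the nonlinear error by the square of the $\theta^\be$-weighted norm. There are three ingredients. Antisymmetry of the connection removes the leading low-high interaction. The two largest horizontal frequencies in any interaction are comparable. Finally, the null form gains a power of $\theta$ when all inputs are nearly vertical.

\subsection{History and motivation}

On Minkowski space of dimension $1+2$ or $1+3$, Tataru \cite{Tat01} treated small critical Besov data and introduced the null frame spaces. Small critical Sobolev data were treated by Tao \cite{Tao} for spheres, by Krieger \cite{Kri} for $\Hp^2$, and by Tataru \cite{Tat05} for general targets. The large data theory on $\R^{1+2}$ is due to Sterbenz and Tataru \cite{ST1,ST2}, Krieger and Schlag \cite{KS}, and Tao \cite{Tao3}.

On curved backgrounds and without symmetry, the critical results known to us are those of Lawrie \cite{Law} and of \cite{LOS}, both in dimension at least four. For $d=2$, Gavrus, Jao and Tataru \cite{GJT} proved local well-posedness in $H^s$, $s>1$, for general metrics. On $\Hp^2$, equivariant maps were studied in \cite{LOS1,LOS3}. Li, Ma and Zhao \cite{LMZ} and Li \cite{Li} proved the asymptotic stability of harmonic maps $\Hp^2\to\Hp^2$ under perturbations that are small in $H^2\times H^1$, one derivative above the energy. Recently Dai and Wang \cite{DW} obtained global solutions of semilinear equations with derivative nonlinearities on asymptotically hyperbolic manifolds of dimension $d\ge3$, for small multiples of fixed smooth data.

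Several of our tools have precedents. Tataru \cite{Tat01h} used a conformal map to Minkowski space to study waves on $\Hp^d$. Almost conservation of dyadic energies, and improved null form bounds for dispersed inputs, appear in \cite{ST1}. Morawetz estimates on $\Hp^d$ were used in \cite{IS}. The mechanism behind Theorem~\ref{t:large} is that of Coleman's Q-balls \cite{Col}.

\section{Geometric and functional preliminaries}

\subsection{Notation}
Until Section~\ref{s:large} we assume $d\in\{2,3\}$ and $u_\infty=0$. We write $f^b=f(\cdot+b)$ and $\de_bf=f^b-f$. The letter $G$ stands for a generic coefficient, and tensor indices are dropped when only size matters.

The constant $\de>0$ comes from Theorem~\ref{t:flat}, and $\gamma=\gamma(\de)>0$ comes from Lemma~\ref{l:five}. Throughout,
\[
\eta=\frac{\de}{100},\qquad \be=\frac{\min(\gamma,\eta)}{10},\qquad \s\in\Big\{0,\frac\be2\Big\},\qquad \nu=\s-\be<0 .
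\]
We then choose $\eps_1$, $\ell$, $\eps_2$, $\eps_3$, $\eps_4$ and $\eps_0$ small, in this order. Implicit constants may depend on parameters already chosen and on cutoff functions. They never depend on the solution, the time interval or the position in $\R\times\Hp^d$.

\subsection{Geometry of the domain}
Write $\Hp^d=\{(x,y):x\in\R^{d-1},\ y=e^z>0\}$ with metric $y^{-2}(dx^2+dy^2)$, and set $\rho=(d-1)/2$. Then $-\Delta_{\Hp^d}\ge\rho^2$. Translations in $x$ are isometries, which we call \emph{horizontal}.

Given a point $p=(t_p,x_p,y_p)$, move it to $(0,0,1)$ by translations in $t$ and $x$ and a dilation. The \emph{chart at $p$} is
\[
X=(X^0,X',X^d)=\ell^{-1}(y\sinh t,\ x,\ y\cosh t-1).
\]
In it the metric is $\ell^2y^{-2}$ times the Minkowski metric, and
\begin{equation}\label{conf}
\BH=\ell^{-2}y^2(\Box-V^\al\p_\al),\qquad V=\p\upsilon,\quad \upsilon=(d-1)\log y .
\end{equation}
We cut $\upsilon$ off outside $\{|X|\le200\}$, so that it becomes a test function of size $O(\ell)$. The slice $t=t_p$ is $X^0=0$, and horizontal translations are translations in $X'$.

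Let $B=B_p=\{|X|<1\}$. Fix a cover of $\R\times\Hp^d$ by balls $\frac12B_p$ such that the balls $100B_p$ have bounded overlap. For an interval $J$, we abbreviate $H^s(J\times\Hp^d)$ to $H^s(J)$. This is a spacetime Sobolev norm, computed as an $\ell^2$ sum over the cover.

Let $L_s$ be the operator whose kernel is that of $(1-\p_t^2-\Delta_{\Hp^d})^{s/2}$, multiplied by a cutoff in $|t-t'|$ and hyperbolic distance at a scale $\ll\ell$. Let $K_r$, $r\ll\ell$, be a mollifier at scale $r$ whose kernel depends on the same two quantities. These operators commute with $\BH$ and with all isometries, and $L_s$ is a classical elliptic pseudodifferential operator of order $s$.

\subsection{Geometry of maps}
Let $\Pi(q)$ be the orthogonal projection onto $T_q\NN$. For $Y\in\R^N$ define the antisymmetric matrix $\Omega(q)[Y]=[d\Pi_q(\Pi Y),\Pi(q)]$. For tangent vectors, $\Omega[Y]Y'=\sS(Y,Y')$. We extend $\sS$ to the symmetric form $\Omega[Y]Y'+\Omega[Y']Y-\sS(\Pi Y,\Pi Y')$ on $\R^N$. Then
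\begin{equation}\label{anti}
\sS(q)(Y,Y')=\Omega(q)[Y]Y'\qquad\text{for all }Y\in T_q\NN,\ Y'\in\R^N .
\end{equation}
Extend $\sS$ and $\Omega$ smoothly to $q\in\R^N$, keeping their symmetries. In flat coordinates put
\[
\QQ(\phi,\psi)=\p^\al\phi\,\p_\al\psi,\qquad \sF(u)=\sS(u)(\p^\al u,\p_\al u).
\]
If $\bu=(u,\ti u)$ is a pair of $\NN$-valued maps and $w=u-\ti u$, then \eqref{anti} gives
\begin{equation}\label{diff}
\sF(u)-\sF(\ti u)=2A^\al\p_\al w+Rw .
\end{equation}
Here $A_\al=\frac12\big(\Omega(u)[\p_\al u]+\Omega(\ti u)[\p_\al\ti u]\big)=:\Omega(\bu)[\p_\al\bu]$ is antisymmetric. The term $Rw$ equals $(\sS(u)-\sS(\ti u))(\p^\al u,\p_\al\ti u)$, so $R$ has the form $G(\bu)\QQ(\bu,\bu)$.

\subsection{Function spaces on $\R^{1+d}$}
Let $(\tau,\xi',\xi_d)$ be the dual variables. Let $P_k$ localize to $|\xi|\simeq2^k$, and write $\phi_k=P_k\phi$. Let $Q_l$ localize to modulation $||\tau|-|\xi||\simeq2^l$. We use Tao's spaces $S_k$ and $N_k$ of functions with spatial frequency $\simeq2^k$, and set
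\[
\|\phi\|_{S^s}^2=\sum_{k\in\mathbb Z}2^{2sk}\|\phi_k\|_{S_k}^2,\qquad \|G\|_{\Alg}=\|G\|_{L^\infty}+\|G\|_{S^0}.
\]
The norm $N^s$ is defined in the same way as $S^s$, and $\dot\HH^s=\dot H^{d/2+s}\times\dot H^{d/2-1+s}(\R^d)$. For functions on a time slab we use restriction norms.

\begin{thm}[Tao \cite{Tao}, Tataru \cite{Tat05}]\label{t:flat}
The spaces $S_k$, $N_k$ are invariant under spacetime translations and covariant under dyadic scaling. For some small $\de>0$ they have the following properties.
\begin{enumerate}[(i)]
\item With $\|\cdot\|$ the norm of $L^2\dot H^{d/2-1}$,
\begin{gather*}
\|\p\phi_k\|_{L^\infty\dot H^{d/2-1}}+\sup_l2^{l/2}\|Q_l\p\phi_k\|\les\|\phi_k\|_{S_k},\\
\sup_l2^{-l/2}\|Q_lF_k\|\les\|F_k\|_{N_k}\les\min\Big\{\|F_k\|_{L^1\dot H^{d/2-1}},\ \sum_l2^{-l/2}\|Q_lF_k\|\Big\},
\end{gather*}
and $|\int F_k\phi_k|\les2^{-(d-1)k}\|F_k\|_{N_k}\|\phi_k\|_{S_k}$.
\item $\|\phi_k\|_{S_k}\les\|\phi_k[t_0]\|_{\dot\HH^0}+\|\Box\phi_k\|_{N_k}$.
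\item $\Alg$ is an algebra, and $\|P_k(G\phi_j)\|_{S_k}\les2^{-\de(j-k)_+}\|G\|_\Alg\|\phi_j\|_{S_j}$. The same bound holds with $N_k,N_j$ in place of $S_k,S_j$.
\item If $f_{j_0},\phi_{j_1},\psi_{j_2}$ have unit norm in $S_{j_0},S_{j_1},S_{j_2}$ and $j_1\le j_2$, then
\begin{align*}
\|P_k\QQ(\phi_{j_1},\psi_{j_2})\|_{N_k}&\les2^{-\de|j_2-k|},\\
\|P_k(f_{j_0}\QQ(\phi_{j_1},\psi_{j_2}))\|_{N_k}&\les2^{-\de|\max(j_0,j_2)-k|}\,2^{-\de(j_0-j_1)_+}.
\end{align*}
\item Suppose $\|\phi\|_\Alg\les1$ and $\|\phi_k\|_{S_k}\le c_k$, where $c\in\ell^2$ is bounded in norm and $c_j\le2^{\de|j-k|}c_k$. Then $\|P_kG(\phi)\|_{S_k}\les c_k$ for smooth $G$.
\item Let $\phi,\psi$ have unit norm in $S_{j_1},S_{j_2}$, and let $|j_1|,|j_2|,|k|\le M$. For $l\le0$,
\[
\|P_kQ_l(\phi\psi)\|_{L^2}\les2^{CM}2^{(\de-1/2)l}.
\]
If $l\le-C(M+1)$, and $\phi',\psi'$ are the parts of $Q_{\le l}\phi,Q_{\le l}\psi$ on which $\operatorname{sgn}(\tau)\xi/|\xi|$ lies in two antipodal caps of radius $2^{l/2}$, then
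\[
\|\phi'\psi'\|_{L^2}\les2^{CM}2^{(d-1)l/4}.
\]
\item Smooth $\NN$-valued data that are constant outside a compact set and small in $\dot\HH^0$ yield a global smooth solution of $\Box u=\sF(u)$ with $\|u\|_{S^0}\les\|u[0]\|_{\dot\HH^0}$.
\end{enumerate}
\end{thm}

Parts (i)--(iv) and (vi) are from \cite{Tao}; see Theorem~3 there and its proof. The first bound in (vi) is the improved $\dot X^{d/2,1/2,\infty}$ product estimate (Lemma~13). The second is H\"older's inequality for the null frame components of $S_k$. The Moser estimate (v) and part (vii) are from \cite{Tat05}. A summary for $d=2$ is in \cite[Sections 2 and 5]{ST1}.

\begin{lem}\label{l:sum}
Let $-\de/4\le s_1<0$ and $-\de/4\le s_2\le0$. Then
\begin{align}
\|G\phi\|_{S^{s_1}}\les\|G\|_\Alg\|\phi\|_{S^{s_1}},\qquad \|GF\|_{N^{s_1}}&\les\|G\|_\Alg\|F\|_{N^{s_1}},\label{W1}\\
\|\phi\psi\|_{S^{s_1+s_2}}+\|\QQ(\phi,\psi)\|_{N^{s_1+s_2}}&\les\|\phi\|_{S^{s_1}}\|\psi\|_{S^{s_2}}\quad(s_2<0),\label{W2}\\
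\|f\QQ(\phi,\psi)\|_{N^{s_1+s_2}}&\les\|f\|_{S^{s_1}}\|\phi\|_{S^{s_2}}\|\psi\|_{S^0}.\label{W3}
\end{align}
After decreasing $\de$ we also have, for $j_1\le j_2$,
\begin{equation}\label{C1}
\|P_k(G\QQ(\phi_{j_1},\psi_{j_2}))\|_{N_k}\les2^{-\de|j_2-k|}\|G\|_\Alg\|\phi_{j_1}\|_{S_{j_1}}\|\psi_{j_2}\|_{S_{j_2}}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{C1}, combine (iii) with the bilinear bound in (iv) if $k\le j_2+10$, and use the trilinear bound otherwise. The rest follows from (iii), (iv) and Schur's test. For example, in \eqref{W3} let $j=\max(j_0,j_2)$. The weights contribute at most $2^{\de|j-k|/2}2^{s_1(j-j_0)}$, and $j-j_1\le(j-j_0)+(j_0-j_1)_+$. So the summand decays exponentially in the distance from each index to $j$.
\end{proof}

For functions supported in a fixed ball, Bernstein's inequality disposes of the frequencies $k<0$. On such functions, and for $|s|\le\de/4$, the norms $S^s$ increase with $s$, multiplication by test functions is bounded, and
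\begin{equation}\label{emb}
\begin{gathered}
\|\p\phi\|_{L^\infty H^{d/2-1+s}}\les\|\phi\|_{S^s}\les\|\phi\|_{C^{10}},\\
\|F\|_{H^{-1}(\R^{1+d})}\les\|F\|_{N^s}\les\|F\|_{H^{d/2-1+s}(\R^{1+d})}.
\end{gathered}
\end{equation}
For the last inequality, use the $L^1$ bound in (i) where $|\tau|\les\langle\xi\rangle$ and the modulation bound elsewhere.

By translation invariance, spatial differences characterize our norms:
\begin{equation}\label{besov}
\|f\|_{S^s}^2\simeq\int_{\R^d}\|\de_hf\|_{S^{-\eta}}^2\frac{dh}{|h|^{d+2\eta+2s}},\qquad|s|<\eta,
\end{equation}
and likewise for $N^s$ and $\dot\HH^s$. We will also need regularity in time. For $|s|<\eta$ and $b\in\R^{1+d}$ set
\[
\|f\|_{\bS^s}^2=\|f\|_{S^{-\eta}}^2+\sum_{k\ge0}2^{2(s+\eta)k}\sup_{|b|\le2^{-k}}\|\de_bf\|_{S^{-\eta}}^2 .
\]
For $f$ supported in a fixed ball, this norm dominates $\|f\|_{S^s}$.

\section{The local theory: Wave maps in a conformal chart}

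Fix a chart. For $0\le\lambda\le1$ consider the flat problem
\begin{equation}\label{flat}
\Box u=\sF(u)+\lambda V^\al\p_\al u\qquad\text{on }[-100,100]\times\R^d .
\end{equation}
The added term is tangent to $\NN$, so the constraint $u\in\NN$ propagates. Call $\bu=(u,\ti u)$ \emph{admissible} on an interval if $\|\bu\|_{S^0}\le\eps_1$ and both components are translates of smooth $\NN$-valued solutions of \eqref{flat} with compact spatial support. With $A$ and $R$ as in \eqref{diff}, put
\[
\LL_0=\Box-2A^\al\p_\al-R,\qquad\LL=\LL_0-V^\al\p_\al .
\]

\subsection{The linear estimate}

\begin{prop}\label{p:lin}
Let $\bu$ be admissible and $-\eta\le s\le-\be/2$. For smooth $W$ with compact spatial support, and any $t_0$ in the interval,
\[
\|W\|_{S^s}\les\|W[t_0]\|_{\dot\HH^s}+\|\LL_0W\|_{N^s}.
\]
The same holds with $\LL$ in place of $\LL_0$.
\end{prop}

\begin{proof}
By Theorem~\ref{t:flat}(i), $\|V\p W\|_{N^s}\les\ell\|W\|_{S^s}$. So it suffices to treat $\LL_0$, which we do by Tao's renormalization. Let $c_k$ be a frequency envelope for $\bu$ and $\upsilon$ with slope much smaller than $\be$ and $\|c\|_{\ell^2}\les\eps_1$. By Theorem~\ref{t:flat}(v), it also controls smooth functions of $\bu$.

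\step{Step 1: The gauge.} Set $\Omega_{<k}=P_{\le k-10}\Omega(\bu)$ and $\Gamma_k=\Omega_{<k}[\bu_k]$. The matrix $\Gamma_k$ is antisymmetric, has frequency $\simeq2^k$, and satisfies $\|\Gamma_k\|_{S_k}\les c_k$. Define
\[
U_{k+1}=U_k(I-\Gamma_k),\qquad U_{-\infty}=I,\qquad U=U_{+\infty}.
\]
The product converges because $\bu$ is smooth with compact support, and $U_k$ has frequency $\les2^k$. We have
\[
U_{k+1}U_{k+1}^T=U_kU_k^T-U_k\Gamma_k^2U_k^T,
\]
so $\|U_k\|_{L^\infty}\les1$. From $U_k=I-\sum_{i<k}U_i\Gamma_i$ and Theorem~\ref{t:flat}(iii) we get $\|P_jU_k\|_{S_j}\les c_j\sup_{i<k}\|U_i\|_\Alg$. By induction, $\|U_k\|_\Alg\les1$ and $\|P_jU_k\|_{S_j}\les c_j$. The tails $U_{>k}=\prod_{i>k}(I-\Gamma_i)$ obey the same bounds. Finally $\|UU^T-I\|_\Alg\les\sum c_k^2$, so $U$ is invertible in $\Alg$.

With $E_\al=\p_\al U+UA_\al$, we have
\begin{equation}\label{conj}
\Box(UW)=U\LL_0W+URW+2E^\al\p_\al W+(\Box U)W .
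\end{equation}
Let $\|\cdot\|_\op$ be the operator norm from $S^s$ to $N^s$. For dyadic pieces of unit norm, Theorem~\ref{t:flat}(iii),(iv) and Schur's test give
\begin{equation}\label{op}
\begin{gathered}
\|f_{j_0}\p^\al\phi_{j_1}\p_\al\|_\op\les2^{-\de(j_0-j_1)_+},\\
\|\QQ(\phi_{j_1},\psi_{j_2})\|_\op\les2^{-\be|j_1-j_2|/4},\qquad\|F_k\|_\op\les\|F_k\|_{N_k}.
\end{gathered}
\end{equation}
In particular $\|UR\|_\op\les\eps_1^2$.

\step{Step 2: The first order term.} Let $D_i=U_{i+1}\Omega_{<i+1}-U_i\Omega_{<i}$. This has frequency $\les2^i$, and $\|P_jD_i\|_{S_j}\les2^{-\de(i-j)}c_i$. Differentiating $U=I-\sum_kU_k\Omega_{<k}[\bu_k]$ gives
\[
E_\al=\sum_{k\le i}D_i[\p_\al\bu_k]-\sum_{i<k}\p_\al D_i[\bu_k].
\]
In both sums the derivative falls on the factor with the lower index. By \eqref{op},
\[
\|E^\al\p_\al\|_\op\les\sum_{i,k}2^{-\de|i-k|/2}c_ic_k\les\eps_1^2 .
\]

\step{Step 3: The potential.} The recursion yields
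\[
\Box U=-\sum_k\big(2\QQ(U_k,\Gamma_k)+U_k\Box\Gamma_k\big)U_{>k}.
\]
By \eqref{op}, both $\QQ(U_k,\Gamma_k)$ and $\QQ(\Omega_{<k},\bu_k)$ have operator norm $\les c_k^2$. The remaining terms of $\Box\Gamma_k$ are $\Omega_{<k}[\Box\bu_k]$ and $\Box\Omega_{<k}[\bu_k]$, and they have frequency $\simeq2^k$. By \eqref{flat} and $V\p u=\QQ(\upsilon,u)$, they are averages of expressions $G\QQ(\phi,\psi)$. Here $\|G\|_\Alg\les1$, and $\phi,\psi$ are translates of $\bu$ or $\upsilon$. For $j_1\le j_2$, \eqref{op} and \eqref{C1} give
\[
\|P_k(G\QQ(\phi_{j_1},\psi_{j_2}))\|_\op\les\min\big(2^{-\be(j_2-j_1)/4},\,2^{-\de|j_2-k|}\big)c_{j_1}c_{j_2}.
\]
This sums to $O(c_k^2)$. Hence $\|\Box U\|_\op\les\eps_1^2$.

\step{Step 4: Conclusion.} Applying \eqref{W1} to the free wave with data $W[t_0]$ shows that $\|(UW)[t_0]\|_{\dot\HH^s}\les\|W[t_0]\|_{\dot\HH^s}$. Now apply Theorem~\ref{t:flat}(ii) to \eqref{conj}, multiply by $U^{-1}$, and absorb the term $O(\eps_1^2)\|W\|_{S^s}$.
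\end{proof}

\subsection{Existence for short times}

\begin{prop}\label{p:exist}
Smooth compactly supported $\NN$-valued data with $\|u[0]\|_{\dot\HH^0}\ll\eps_1$ yield a smooth solution of \eqref{flat} with $\|u\|_{S^0}\les\|u[0]\|_{\dot\HH^0}$.
\end{prop}

\begin{proof}
Suppose first that $u$ is a smooth solution with $\|u\|_{S^0}\le\eps_1/2$. For spatial $h$ the pair $(u^h,u)$ is admissible, and $\LL_0\de_hu=\lambda\de_h(V\p u)$. Proposition~\ref{p:lin} with $s=-\eta$ and \eqref{besov} give
\[
\|u\|_{S^0}\les\|u[0]\|_{\dot\HH^0}+\|V\p u\|_{N^0}\les\|u[0]\|_{\dot\HH^0}+\ell\|u\|_{S^0},
\]
which is the claimed bound. Dividing by $|h|$ and letting $h\to0$ instead, we find
\[
\|\nabla u\|_{S^{-\eta}}\les\|\nabla u[0]\|_{\dot\HH^{-\eta}}+\|u\|_{S^0}.
\]
Thus $\p u$ is bounded in $L^\infty L^6$. For $d\le3$ this closes the classical covariant energy estimates (cf.\ \cite{SS}). Indeed, with $D$ the pullback connection, the source in the wave equation for $D\p u$ is controlled by $\|\p u\|_{L^6}^3$ at the energy level. At the next level it is controlled by $\|\p u\|_{L^6}^2\|D\p u\|_{L^6}+\|\p u\|_{L^6}^3\|\p u\|_{L^\infty}$, which is linear in the unknown norm. So all Sobolev norms of $u$ are bounded, uniformly in $\lambda$.

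It follows that the set of $\lambda$ for which the proposition holds is closed. It is open by smooth dependence on $\lambda$ and the bound just proved. It contains $0$ by Theorem~\ref{t:flat}(vii).
\end{proof}

For $f\in C_c^\infty(\{y>0\})$ and $0\le s\le2$ we have $\|f\|_{\dot H^s(\R^d)}\les\|y^{d/2-s}f\|_{H^s(\Hp^d)}$. This is immediate for $s=0,2$ and follows in general by interpolation. Consequently, data on $\{t=t_p\}$ that are small in $\HH^0$ become, after extension by zero, flat data that are small in $\dot\HH^0$. By \eqref{conf} and finite speed of propagation, the solution of \eqref{flat} with $\lambda=1$ solves \eqref{wm} on $100B_p$. We identify the two solutions there.

\subsection{Localized estimates}

\begin{lem}\label{l:weak}
Let $\bu,w$ be smooth and supported in a fixed ball, with $\|\bu\|_\Alg\les1$. Let $F$ be a sum of terms $G(\bu)\QQ(\bu,w)$ and $G(\bu)\QQ(\bu,\bu)w$. Then, in spacetime Sobolev norms,
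\[
\|F\|_{H^{-1}}\les\|\bu\|_{S^{-\be}}\|w\|_{S^{-\be}},\qquad\|F\|_{H^{d/2-15/8}}\les\|\bu\|_{S^0}\|w\|_{S^{-\be}}.
\]
\end{lem}

\begin{proof}
Lemma~\ref{l:sum} gives $\|F\|_{N^{-2\be}}\les\|\bu\|_{S^{-\be}}\|w\|_{S^{-\be}}$, and the first bound follows from \eqref{emb}. For the second, normalize the right side to be $1$. Let $F_{j,n}$ be the part of $F$ with spatial frequency $2^j$ and spacetime frequency $2^n$. Theorem~\ref{t:flat}(i) gives $\|F_{j,n}\|_{L^2}\les2^{n/2-(d/2-1-2\be)j}$, which suffices if $d=2$.

If $d=3$, Sobolev embedding bounds $F$ in $L^\infty L^q$ with $1/q=(2+\be)/3$. Hence also $\|F_{j,n}\|_{L^2}\les2^{(1/2+\be)j}$. Use this for $j<0$. For $j\ge0$ use the geometric mean of the two bounds, which is at most $2^{n/4+2\be j}$.
\end{proof}

\begin{prop}\label{p:loc}
Let $u,\ti u$ be wave maps whose data at time $t_p$ satisfy \eqref{data} and have $\HH^0$ norm at most $\eps_2$. Let $w=u-\ti u$, $B=B_p$, $e=\|(u,\ti u)\|_{H^{d/2}(B)}$ and $\chi\in C_c^\infty(B)$. Then
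\begin{gather}
\|u\|_{H^{d/2+\s}(2B)}\les\|u[t_p]\|_{\HH^\s(100B\cap\{t=t_p\})},\label{La}\\
\|\chi u\|_{\bS^\s}\les\|u\|_{H^{d/2+\s}(B)},\qquad\|\chi w\|_{\bS^\nu}\les\|w\|_{H^{d/2+\nu}(B)}.\label{Lb}
\end{gather}
Moreover, multiplication by a smooth function of finitely many translates of $\chi u$ is bounded on $\bS^\nu$.
\end{prop}

\begin{proof}
\step{Step 1: Two local forms of Proposition~\ref{p:lin}.} Let $W$ be smooth, and let $\chi$ be any test function. Suppose $\ti\chi=1$ on the light cones that join $\operatorname{supp}\chi$ to $\{X^0=0\}$. Solving the linear equation with data and source cut off by $\ti\chi$, and using finite speed of propagation, we get
\begin{equation}\label{locA}
\|\chi W\|_{S^s}\les\|(\ti\chi W)[0]\|_{\dot\HH^s}+\|\ti\chi\LL W\|_{N^s}.
\end{equation}
If instead $\chi$ is supported in a ball $O$, then
\begin{equation}\label{locB}
\|\chi W\|_{S^s}\les\|W\|_{H^{d/2+s}(O)}+\|\chi\LL W\|_{N^s}.
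\end{equation}
To see this, apply Proposition~\ref{p:lin} to $\chi W$ at a time where it vanishes. The commutator terms without $A$ are handled by \eqref{emb}. The term $A^\al\p_\al\chi\,W$ lies in $L^1\dot H^{d/2-1+s}$, because $A$ is bounded in $L^\infty\dot H^{d/2-1}$ and $s<0$.

By \eqref{diff}, $\LL w=0$. This includes $w=u$ when $\ti u=0$. For the pair $(u^b,u)$ we have $\LL\de_bu=\de_bV^\al\p_\al u^b$. Below we enlarge cutoffs a fixed number of times without changing notation.

\step{Step 2: Proof of \eqref{La}.} Apply \eqref{locA} with $s=-\eta$, first to $u$ and then to $\de_hu$ for spatial $h$. By \eqref{besov}, the right side of \eqref{La} controls $\|\chi u\|_{S^\s}$ for a cutoff equal to $1$ on $4B$. This gives the spatial regularity. In the region $|\tau|\ge2|\xi|$ the operator $\Box-V\p$ is elliptic, and Lemma~\ref{l:weak} bounds $\sF(\chi u)$ in $H^{d/2-15/8}\subset H^{d/2+\s-2}$. This proves \eqref{La}, and in particular $e\les\eps_2$.

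\step{Step 3: First differences.} For small $b\in\R^{1+d}$, \eqref{locB} gives
\[
\|\de_b(\chi u)\|_{S^s}\les\|\de_b(\chi u)\|_{H^{d/2+s}}+|b|\,\|u\|_{H^{d/2+s}(B)}.
\]
Taking $s=-\eta$ and summing over scales gives the first bound in \eqref{Lb}. Taking $s=s_*:=-\eta-\nu$ gives
\begin{equation}\label{mu}
\sum_{k\ge0}2^{2(\nu+\eta)k}\sup_{|b|\le2^{-k}}\|\de_b(\chi\bu)\|_{S^{s_*}}^2\les e^2 .
\end{equation}
By the mean value theorem, Theorem~\ref{t:flat}(v) and \eqref{W1}, the same bound holds for $G(\chi\bu)$. Now $\de_b(Gf)=G^b\de_bf+(\de_bG)f$, and $s_*+\nu=-\eta$. So the last assertion of the proposition follows from \eqref{W1} and \eqref{W2}.

\step{Step 4: Second differences.} By \eqref{locB}, $\|\chi w\|_{S^\nu}\les\|w\|_{H^{d/2+\nu}(B)}$. Next,
\[
\LL\de_bw=\de_b(2A^\al+V^\al)\p_\al w^b+(\de_bR)w^b .
\]
The terms involving $A$ and $R$ have the forms
\[
G\QQ(\de_b\bu,w),\quad(\de_bG)\QQ(\bu,w),\quad Gw\QQ(\de_b\bu,\bu),\quad(\de_bG)w\QQ(\bu,\bu),
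\]
up to translations. By Lemma~\ref{l:sum},
\[
\|\chi\LL\de_bw\|_{N^{-\eta}}\les\big(\|\de_b(\chi\bu)\|_{S^{s_*}}+|b|\big)\|w\|_{H^{d/2+\nu}(B)}.
\]
Apply \eqref{locB} with $s=-\eta$ to $\de_bw$ and sum using \eqref{mu}. This gives the second bound in \eqref{Lb}.
\end{proof}

\begin{cor}\label{c:unit}
Suppose $u[t_0]$ satisfies \eqref{data} and $\|u[t_0]\|_{\HH^0}\le\eps_3$. Then $u$ exists and is smooth for $|t-t_0|\le20$. The norms $\|u[t]\|_{\HH^\s}$ and $\|u\|_{H^{d/2+\s}(J)}$ are all comparable, where $t$ ranges over this interval and $J$ over its subintervals of length at least $1/10$.
\end{cor}

\begin{proof}
By uniqueness, the solutions in the charts centered on $\{t=t_0\}$ fit together on a slab of width $\simeq\ell$. Square and sum \eqref{La} over these charts. Then square and sum the first bound in \eqref{Lb} over charts centered at a nearby time $t$. This gives $\|u[t]\|_{\HH^\s}\les\|u[t_0]\|_{\HH^\s}$ for $|t-t_0|\le c\ell$, with the smallness of $u[t]$ maintained by continuity. Iterate in both time directions. The same two sums compare the slice norms with the slab norms.
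\end{proof}

\section{A precise form of the main theorem and outline of the proof}

From now on $h\in\R^{d-1}$ is horizontal, and $d\mu(h)=|h|^{-(d-1)-2\be}dh$. Define
\[
\|f\|_{Z^s(J)}^2=\int\|y^\be\de_hf\|_{H^s(J)}^2\,d\mu(h).
\]
By Plancherel, $\|f\|_{Z^0(J)}$ is a multiple of $\|y^\be|D_x|^\be f\|_{L^2(J)}$. Our controlling norm is
\[
M_\s(J)=\sup_{t\in J}\|u[t]\|_{\HH^\s}+\|u\|_{Z^{d/2+\nu}(J)}.
\]

\begin{thm}\label{t:main1}
Under the hypotheses of Theorem~\ref{t:main} the solution is global and smooth, and the following hold.
\begin{enumerate}
\item \emph{Spacetime bounds:} $M_\s(\R)\les\|u[0]\|_{\HH^\s}$ for $\s\in\{0,\be/2\}$.
\item \emph{Scattering:} $u$ scatters to free waves in $\HH^s$ for $0\le s<\be/2$.
\item \emph{Pointwise decay:} $\|u(t)\|_{L^\infty}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{thm}

The theorem will follow from an a priori estimate.

\begin{prop}\label{p:ap}
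There is a constant $C_0$ with the following property. If $u$ is a smooth wave map on $[0,T]$, $T\ge1$, with data \eqref{data} and $M_0([0,T])\le\eps_4$, then $M_\s([0,T])\le C_0\|u[0]\|_{\HH^\s}$.
\end{prop}

We prove it by applying energy and Morawetz identities to $L_su$ and $L_s\de_hu$. After localization to a ball $B$, the nonlinear errors have the form treated in the next proposition. With $h$ measured in the chart, let
\[
z_\s(B)^2=\|u\|_{H^{d/2+\nu}(B)}^2+\int_{|h|\le1}\|\de_hu\|_{H^{d/2+\nu}(B)}^2\,d\mu(h).
\]

\begin{prop}\label{p:err}
Let $u,\ti u,w,B,e$ be as in Proposition~\ref{p:loc}. Let $\AAA$ be a scalar classical pseudodifferential operator on $\R^{1+d}$ with purely imaginary principal symbol, whose kernel is real and compactly supported in $B\times B$.
\begin{enumerate}[(a)]
\item If $\AAA$ has order $d-1+2\nu$, then $|\langle\sF(u)-\sF(\ti u),\AAA w\rangle|\les e\,\|w\|_{H^{d/2+\nu}(B)}^2$.
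\item If $\AAA$ has order $d-1+2\s$, then $|\langle\sF(u),\AAA u\rangle|\les\|u\|_{H^{d/2}(B)}\,z_\s(B)^2$.
\end{enumerate}
The constants depend on finitely many seminorms of $\AAA$.
\end{prop}

Section~\ref{s:err} proves Proposition~\ref{p:err}. Section~\ref{s:proof} proves Proposition~\ref{p:ap} and Theorem~\ref{t:main1}.

\section{Analysis of the nonlinear errors}\label{s:err}

We need two lemmas, which express the gain in the null form for nearly vertical waves.

\begin{lem}\label{l:narrow}
Let $\psi_1,\psi_2,\psi_3$ be Schwartz functions of unit norm in $S_{j_1},S_{j_2},S_{j_3}$, where $|j_i|\le M$. If they have Fourier support in $\{|\xi'|\les\theta\}$ and $\theta\le1$, then
\[
\Big|\int\QQ(\psi_1,\psi_2)\psi_3\Big|\les2^{CM}\theta^{\de/4}.
\]
\end{lem}

\begin{proof}
By Theorem~\ref{t:flat}(i),(iv) we may assume $\theta\le2^{-C'(M+1)}$ with $C'$ large. We use $2\QQ(\psi_1,\psi_2)=\Box(\psi_1\psi_2)-\psi_1\Box\psi_2-\psi_2\Box\psi_1$ and integrate by parts. By symmetry it suffices to bound
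\[
\int\Box\psi_3\cdot\psi_1\psi_2=\sum_l\int Q_l\Box\psi_3\cdot\psi_1\psi_2,\qquad\text{where }\ \|Q_l\Box\psi_3\|_{L^2}\les2^{CM}2^{l/2}.
\]
Let $r=\theta^{1/4}$. By the first bound in Theorem~\ref{t:flat}(vi), the terms with $2^l\le r$ sum to $O(2^{CM}r^\de)$.

Suppose $2^l>r$ and $l\le M+10$. Split $\psi_1$ and $\psi_2$ at modulation $r^2$. By Bernstein's inequality in $\xi'$, the parts of higher modulation are $O(2^{CM}r^{-1}\theta^{1/2})$ in $L^2L^\infty$. We pair them with the other factor in $L^\infty L^2$. The parts of lower modulation have Fourier support within $O(r^2)$ of the two null lines $\{\xi'=0,\ \tau=\pm\xi_d\}$. A product of parts near the same line has modulation $O(r^2)$ and does not contribute. A product of parts near different lines is $O(2^{CM}r^{1/2})$ in $L^2$, by the second bound in Theorem~\ref{t:flat}(vi). So these $l$ contribute $O(2^{CM}\theta^{1/8})$.

If $l>M+10$, then $\psi_1$ or $\psi_2$ must have modulation $\gtrsim2^l$. That factor is $O(2^{CM}2^{-3l/2}\theta^{1/2})$ in $L^2L^\infty$, and the sum over $l$ converges.
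\end{proof}

For $k\ge0$ define three norms:
\begin{gather*}
[f]_k=\|P_{\le k}f\|_{S^0}+2^{\eta k}\|P_{>k}f\|_{S^{-\eta}},\\
[f]_k'=[f]_k+\|P_{\le k}f\|_{L^\infty},\qquad[f]_k^\flat=2^{\eta k}\|f\|_{S^{-\eta}}.
\end{gather*}

\begin{lem}\label{l:five}
Let $\omega$ have spatial frequency $\simeq2^k$, and let
\[
\Lambda=2^{(d-1)k}\int G_1G_2\,\QQ(\phi,\psi)\,\omega .
\]
Then
\begin{align}
|\Lambda|&\les[G_1]_k'\,[G_2]_k'\,[\phi]_k^\flat\,[\psi]_k^\flat\,\|\omega\|_{S_k},\tag{I}\\
|\Lambda|&\les[G_1]_k'\,[G_2]_k^\flat\,[\phi]_k\,[\psi]_k\,\|\omega\|_{S_k}.\tag{II}
\end{align}
If all five factors have Fourier support in $\{|\xi'|\les\theta2^k\}$ and $\theta\le1$, both bounds improve by a factor $\theta^\gamma$. Here $\gamma>0$ depends only on $\de$.
\end{lem}

\begin{proof}
Scale to $k=0$ and normalize all norms to be $1$. By Lemma~\ref{l:sum}, $G=G_1G_2$ is bounded in $\Alg+S^{-\eta}+S^{-2\eta}$. In case (II) the $\Alg$ part is absent. Consider the contribution of $\phi_{j_1},\psi_{j_2}$, say with $j_1\le j_2$, and let $M=|j_1|+|j_2|$.

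For the $\Alg$ part, \eqref{C1} gives the bound $2^{-\de|j_2|}2^{\eta(j_1+j_2)}$. For a part in $S^{-s}$, $s\in\{\eta,2\eta\}$, the trilinear estimate gives
\[
2^{\eta(j_1)_++\eta(j_2)_+}\sum_{j_0}2^{sj_0}\,2^{-\de|\max(j_0,j_2)|}\,2^{-\de(j_0-j_1)_+}.
\]
Both are $O(2^{-\eta M/2})$. This proves (I) and (II).

Now assume the support condition, and let $F=\QQ(\phi_{j_1},\psi_{j_2})$. By Theorem~\ref{t:flat}(iii),(iv), the part $P_{<-M'}F$ contributes $O(2^{CM}2^{-\de M'})$. The rest of $F$ is paired with the pieces $P_i(G\omega)$, $-M'-2\le i\le M+10$. These have norm $O(2^{CM})$ in $S_i$ and horizontal frequency $\les\theta$. By Lemma~\ref{l:narrow} they contribute $O(2^{C(M+M')}\theta^{\de/4})$. Optimizing in $M'$ gives $O(2^{CM}\theta^{c})$ for some $c=c(\de)>0$. A weighted geometric mean with the previous bound gives $O(2^{-\eta M/4}\theta^\gamma)$, which is summable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:err}]
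Choose $\chi\in C_c^\infty(B)$ equal to $1$ on a neighborhood of the region where the kernel of $\AAA$ lives. Replace $u,\ti u,w$ by $\chi u,\chi\ti u,\chi w$, so that the bounds \eqref{Lb} apply to them. In case (a) let $s=\nu$ and $F=2A^\al\p_\al w+Rw$. In case (b) let $s=\s$, $w=u$, $F=\sF(u)$, $\bu=(u,u)$ and $e=\|u\|_{H^{d/2}(B)}$. We must bound $\langle F,\AAA w\rangle$.

\step{Step 1: Reduction to a model operator.} Lemma~\ref{l:weak} gives
\[
\|F\|_{H^{d/2-15/8}}\les e\,\|w\|_{H^{d/2+\nu}(B)}.
\]
Hence operators of order $d-2+2s$ contribute acceptably, and only the principal symbol of $\AAA$ matters. It is imaginary and odd.

Consider first its part supported in $|\tau|\ge2|\xi|$. Modulo lower order terms, the corresponding operator is $\mathcal C(\Box-V\p)$, where $\mathcal C$ is real of order $d-3+2s$ with imaginary principal symbol. Since $(\Box-V\p)w=F$ where $\chi=1$, this part contributes $\langle F,\mathcal CF\rangle$. The symmetric part of $\mathcal C$ has order $d-4+2s$, so this is $O(\|F\|_{H^{d/2-2+s}}^2)$, which is acceptable.

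The remaining part is supported in $|\tau|\le3|\xi|$. Expand it in spherical harmonics as a rapidly convergent sum of symbols $i\,a(X)m(\tau,\xi)$. Here $a$ is a real test function supported where $\chi=1$, and $m$ is real, odd, homogeneous and supported in $|\tau|\le4|\xi|$. Up to a smoothing operator,
\[
i\,m(D)=\sum_{k\ge0}2^{(d-1+2s)k}\,p_k\kappa_kp_k .
\]
The operator $p_kf=\int p_k(b)f^b\,db$ is a spatial Littlewood--Paley operator with a real even kernel of integral zero. The operator $\kappa_kf=\int\kappa_k(b)f^b\,db$ has a real odd Schwartz kernel on $\R^{1+d}$, at scale $2^{-k}$. Commuting $a$ with the first $p_k$ produces a lower order operator. So it remains to bound $\sum_k2^{2sk}|\mathcal F_k|$, where
\[
\mathcal F_k=2^{(d-1)k}\int a\,p_kF\cdot\kappa_k\phi,\qquad\phi=p_kw .
\]
All integrals in $b$ below are against rapidly decreasing functions of $2^kb$. By subadditivity, our bounds on $\de_b$ grow at most polynomially in $2^k|b|$, so we state them for $|b|\le2^{-k}$.

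\step{Step 2: Antisymmetry.} In both cases $p_kF$ contains the term $2A^\al\p_\al\phi$. In its contribution, substitute $b\mapsto-b$, translate by $b$ and integrate by parts. Since $\kappa_k$ is odd and $A$ is antisymmetric, we obtain
\[
2\int aA^\al\p_\al\phi\cdot\kappa_k\phi=\iint\kappa_k(b)\Big[\big(\p_\al(aA^\al)\big)^b\phi^b\cdot\phi-\de_b(aA^\al)\p_\al\phi\cdot\phi^b\Big]dX\,db .
\]
We eliminate $\Box\bu$ from $\p_\al(aA^\al)$ using the equation, which holds on $\operatorname{supp}a$. With $\Omega=\Omega(\bu)$, the integrand becomes a sum of the terms
\begin{equation}\label{forms1}
a\Omega\,\QQ(\de_b\bu,\phi)\,\phi^b,\qquad\de_b(a\Omega)\,\QQ(\bu^b,\phi)\,\phi^b,\qquad G^b\phi^b\,\QQ(f^b,\bu^b)\,\phi .
\end{equation}
Here $f\in\{a,\upsilon,\bu\}$, and $G$ is a smooth function of $\bu$, possibly multiplied by $a$. We estimate the first term by (I). We estimate the other two by (II), with $G_2=\de_b(a\Omega)$ and $G_2=\phi^b$ respectively. By \eqref{Lb} and Theorem~\ref{t:flat}(v),
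\begin{equation}\label{size}
[\bu]_k+[\de_b\bu]_k^\flat\les e,\qquad[G]_k'+[\de_bG]_k^\flat+[f]_k\les1 .
\end{equation}

\step{Step 3: Proof of (a).} We have
\[
p_kF=2A^\al\p_\al\phi+2\int p_k(b)\,\de_bA^\al\p_\al w^b\,db+p_k(Rw).
\]
By Step~2, the first term contributes $O(e\|\phi\|_{S_k}^2)$ to $\mathcal F_k$. Lemma~\ref{l:sum} gives
\[
\|\de_bA^\al\p_\al w^b\|_{N^{\nu-\eta}}\les\|\de_b\bu\|_{S^{-\eta}}\|w\|_{S^\nu},\qquad\|Rw\|_{N^\nu}\les e^2\|w\|_{S^\nu}.
\]
The sequence $2^{\eta k}\sup_{|b|\le2^{-k}}\|\de_b\bu\|_{S^{-\eta}}$ has $\ell^2$ norm $O(e)$. By duality and Cauchy--Schwarz, $\sum_k2^{2\nu k}|\mathcal F_k|\les e\|w\|_{S^\nu}^2$. This proves (a).

\step{Step 4: The multilinear forms in case (b).} Since $p_k$ has integral zero, $p_kF=\int p_k(b)\de_bF\,db$. By \eqref{anti}, on $\operatorname{supp}a$ this equals
\[
2A^\al\p_\al\phi+\int p_k(b)\Big[\sS(u)(\p^\al\de_bu,\p_\al\de_bu)+(\de_b\sS(u))(\p^\al u^b,\p_\al u^b)\Big]db .
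\]
Hence $\mathcal F_k$ is an average of forms $\Lambda$ with integrands \eqref{forms1} or
\begin{equation}\label{forms2}
a\,\sS(u)\,\QQ(\de_bu,\de_bu)\,\kappa_k\phi,\qquad a\,\de_b\sS(u)\,\QQ(u^b,u^b)\,\kappa_k\phi .
\end{equation}
We estimate the two terms in \eqref{forms2} by (I) and (II) respectively. This assigns a norm $\|\cdot\|$ to each of the five slots of each form.

Every slot is filled by a function $Tg$. The operator $T$ is a translation, a difference $\de_b$, or a convolution localizing to frequency $2^k$. The function $g$ equals $g^0+g^1$, where $g^0$ is a constant or a fixed test function, and $g^1$ is zero or has the form $G(u)u$, possibly multiplied by $a$. In each form at least three slots have $g=u$; call them $u$-slots. By \eqref{size}, $\|Tg\|\les e$ in a $u$-slot and $\|Tg\|\les1$ in every slot.

Let $P'_m$, $m\ge0$, be an inhomogeneous Littlewood--Paley decomposition in $\xi'$. For horizontal $h$, the translate of the original wave map by $h$ is again a wave map. So Proposition~\ref{p:loc} gives
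\[
\sum_m2^{2\be m}\|P'_mg^1\|_{\bS^\nu}^2\les\|g^1\|_{\bS^\nu}^2+\int_{|h|\le1}\|\de_hg^1\|_{\bS^\nu}^2\,d\mu(h)\les z_\s(B)^2 .
\]
Moreover, for each slot and each decaying function $f$,
\[
\sum_{k\ge0}2^{2\nu k}\sup_{|b|\le2^{-k}}\|Tf\|^2\les\|f\|_{\bS^\nu}^2 .
\]
If $T=\de_b$, this is the definition of $\bS^\nu$. Otherwise $\|Tf\|\les\sum_j2^{-\eta(j-k)_+}\|f_j\|_{S_j}$, and it follows from Schur's test because $-\eta<\nu<0$. Together these bounds provide numbers $\zeta_k$ such that, in all slots,
\begin{equation}\label{zeta}
\|P'_mTg^1\|\le2^{\be(k-m)}\zeta_k,\qquad\sum_k2^{2\s k}\zeta_k^2\les z_\s(B)^2 .
\end{equation}
Also $\|P'_mTg^0\|\les2^{-m}\le2^{\be(k-m)}2^{-\be k}$. Summing \eqref{zeta} over $m$ shows that in a $u$-slot
\begin{equation}\label{trade}
2^{-\be k}\|Tu\|\les\zeta_k .
\end{equation}

\step{Step 5: Proof of (b).} Decompose all slots with $P'_m$, and let $m$ be the largest index that occurs. The integral vanishes unless a second slot has index at least $m-5$. Call these two slots distinguished. In the other three we resum to projections $P'_{\le m'}$ with $m'\le m$, which are bounded.

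Lemma~\ref{l:five} gains a factor $2^{-\gamma(k-m)_+}$. By \eqref{zeta}, a distinguished slot contributes $2^{\be(k-m)}\zeta_k$ if it is a $u$-slot, and $2^{\be(k-m)}(\zeta_k+2^{-\be k})$ otherwise. Each distinguished slot of the second kind leaves one more $u$-slot undistinguished. By \eqref{trade}, that $u$-slot converts the factor $2^{-\be k}$ into $\zeta_k$. One further $u$-slot always remains and contributes $e$. Since $2\be<\gamma$,
\[
|\Lambda|\les e\,\zeta_k^2\sum_{m\ge0}2^{-\gamma(k-m)_+}2^{2\be(k-m)}\les e\,\zeta_k^2 .
\]
Multiply by $2^{2\s k}$ and sum using \eqref{zeta}.
\end{proof}

\section{Proofs of Proposition~\ref{p:ap} and Theorem~\ref{t:main1}}\label{s:proof}

We first record the Morawetz identity. Write $\phi=y^\rho\varphi$. Then $\|\phi\|_{L^2(\Hp^d)}=\|\varphi\|_{L^2(dx\,dz)}$, and
\[
y^{-\rho}\BH\phi=(-\p_t^2+\p_z^2-\rho^2+e^{2z}\Delta_x)\varphi .
\]
Let $f=f(z)$ satisfy $f'=g^2$, and set $X_f=f\p_z+\frac12f'$. Integration by parts in $dx\,dz$ gives
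\begin{equation}\label{mor}
\begin{split}
\frac d{dt}\int\varphi_t\,X_f\varphi={}&\int fe^{2z}|\nabla_x\varphi|^2-\int|\p_z(g\varphi)|^2\\
&+\frac12\int(g'^2-gg'')|\varphi|^2-\int y^{-\rho}\BH\phi\,X_f\varphi .
\end{split}
\end{equation}
The third term on the right vanishes wherever $g$ is an exponential.

We need two auxiliary lemmas. The first is used for low frequencies only.

\begin{lem}\label{l:kato}
If $0\in J$, then $\|\phi\|_{Z^0(J)}\les\|\phi[0]\|_{H^1\times L^2}+\|\BH\phi\|_{L^1(J;L^2)}$.
\end{lem}

\begin{proof}
By Duhamel's formula we may assume $\BH\phi=0$. Take the Fourier transform in $x$, and translate in $z$ to make the horizontal frequency a unit vector. We must show that solutions of $\varphi_{tt}-\varphi_{zz}+(\rho^2+e^{2z})\varphi=0$ with energy $1$ satisfy $\iint e^{2\be z}|\varphi|^2\les1$.

The identity \eqref{mor} with $f=1$ gives $\iint e^{2z}|\varphi|^2\les1$, which handles $z\ge0$. Next take $f=\int_{-\infty}^zg^2$, where $g=e^{\be z/2}$ for $z\le0$ and $g=0$ for $z\ge1$. This gives $\iint|\p_z(g\varphi)|^2\les1$. For $z\le0$ we have $|g\varphi(z)|^2\le(1+|z|)\int|\p_z(g\varphi)|^2$. Multiply by $e^{\be z}$ and integrate.
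\end{proof}

\begin{lem}\label{l:Z}
Let $J$ be a unit interval and $J'$ its $\frac12$-neighborhood. Then
\begin{gather}
\|f\|_{Z^s(J)}\les\|f\|_{H^{s+\be}(J')},\qquad\|y\nabla_xf\|_{H^{s-1}(J)}\les\|f\|_{Z^s(J')},\label{Z1}\\
\Big(\sum_Bz_\s(B)^4\Big)^{1/4}\les\|u\|_{Z^{d/2+\nu}(J')},\label{Z2}
\end{gather}
where the sum runs over the balls of the cover that meet $J\times\Hp^d$.
\end{lem}

\begin{proof}
Divide $\Hp^d$ into layers $y\simeq2^n$. By dilation invariance it suffices to treat the layer $y\simeq1$. For the first bound in \eqref{Z1}, use the characterization of $H^\be$ by differences when $|h|\le1$, and the triangle inequality when $|h|>1$. For the second, let $\vartheta(h)$ be a bump function of integral $1$ and write
\[
\nabla_xf=-\int\vartheta\,\nabla_x\de_hf\,dh-\int\nabla\vartheta\,\de_hf\,dh .
\]

The second term in $z_\s(B)^2$ is summable over $B$ by the definition of the $Z$ norm. For the first, let $q(x)$ be the $H^{d/2+\nu}$ norm of $u$ on a fixed large box in the layer, translated horizontally by $x$. Then $|\de_hq(x)|$ is at most the norm of $\de_hu$ on that box. So the part of the $Z$ norm near this layer controls $\|q\|_{\dot H^\be(\R^{d-1})}$. By Sobolev embedding it controls $\|q\|_{L^r}$, where $\frac1r=\frac12-\frac\be{d-1}$. Each ball lies in the boxes indexed by a set of $x$ of measure $\simeq1$. Hence the norms on the balls are bounded in $\ell^r\subset\ell^4$.
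\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ap}]
Write $M_\s=M_\s([0,T])$, $E=\sup_{[0,T]}\|u[t]\|_{\HH^\s}$, $J_n=[-n,T+n]$ and $s=d/2-1+\nu$. By Corollary~\ref{c:unit} and \eqref{Z1}, the solution extends to $J_{10}$. Both $\|u\|_{H^{d/2+\s}}$ and $\|u\|_{Z^{s+1}}$ are $O(E)$ on the two intervals added.

\step{Step 1: The nonlinear errors.} Let $\chi(t)$ be a cutoff with bounded derivatives, supported in $J_7$. Let $\mathcal X$ be $\p_t$, or $\p_z$ plus a constant. We claim that
\begin{gather}
\Big|\int\chi\,\BH L_{s+\be}u\cdot\mathcal XL_{s+\be}u\Big|\les M_0M_\s^2,\label{e1}\\
\int\Big|\int\chi\,y^{2\be}\,\BH L_s\de_hu\cdot\mathcal XL_s\de_hu\Big|\,d\mu(h)\les M_0M_\s^2,\label{e2}\\
\|\BH u\|_{Z^{s-1}(J_7)}\les M_0M_\s,\qquad\|K_r\BH u\|_{L^1(J_7;L^2)}\les_rM_0^2 .\label{e3}
\end{gather}
In \eqref{e1} and \eqref{e2}, insert a partition of unity subordinate to the cover, commute $\BH$ with $L$, and move $L$ to the other factor. By \eqref{conf}, each ball then contributes a term of the type in Proposition~\ref{p:err}, with uniformly bounded operators $\AAA$. For \eqref{e2} the term carries the factor $y_p^{2\be}$. Part (a), applied with $\ti u=u^h$ and $e\les M_0$, gives \eqref{e2}.

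For \eqref{e1}, part (b) bounds the contribution of a unit time interval by
\[
\Big(\sum_B\|u\|_{H^{d/2}(B)}^2\Big)^{1/2}\Big(\sum_Bz_\s(B)^4\Big)^{1/2}.
\]
The first factor is $O(M_0)$. By \eqref{Z2}, the second factors sum over unit intervals to $O(M_\s^2)$.

The first bound in \eqref{e3} follows from the second estimate of Lemma~\ref{l:weak} and \eqref{Lb}. The first estimate of that lemma bounds $\BH u$ in $H^{-1}(\frac12B)$ by $z_0(B)^2$. Taking the $\ell^2$ norm in $B$ and using \eqref{Z2} gives the second bound in \eqref{e3}.

\step{Step 2: Energy.} Let $0\le T'\le T$. Apply the energy identity to $L_{s+\be}u$, with a cutoff that rises on $[-2,-1]$ and falls on $[T'+1,T'+2]$. By \eqref{e1}, the average of the energy of $L_{s+\be}u$ against $-\chi'$ on the latter interval is $O(\|u[0]\|_{\HH^\s}^2+M_0M_\s^2)$. Conservation of the energy of $u$ and the spectral gap give $\|u(t)\|_{L^2}\les\|u[0]\|_{\HH^0}$. By ellipticity of $L_{s+\be}$, we control $\|u\|_{H^{d/2+\s}}$ on a subinterval of length $1/10$. Corollary~\ref{c:unit} now yields
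\begin{equation}\label{energy}
E^2\les\|u[0]\|_{\HH^\s}^2+M_0M_\s^2 .
\end{equation}

\step{Step 3: The unweighted Morawetz estimate.} Apply \eqref{mor} with $f=1$ to $L_{s+\be}u$, and integrate against a cutoff equal to $1$ on $J_4$. The terms containing $\chi'$ are $O(E^2)$. By \eqref{e1},
\[
\|y\nabla_xL_{s+\be}u\|_{L^2(J_4)}^2\les E^2+M_0M_\s^2 .
\]
Set $Y=\|u\|_{Z^s(J_5)}$, a norm one derivative weaker than the one we seek. Since $\nabla_x$ commutes with $L_{s+\be}$, ellipticity and the second bound in \eqref{Z1} give
\[
\|y\nabla_xu\|_{H^{s+\be}(J_3)}^2\les E^2+Y^2+M_0M_\s^2 .
\]
The first bound in \eqref{Z1} then gives
\begin{equation}\label{horiz}
\|y\nabla_xL_su\|_{Z^0(J_2)}^2\les E^2+Y^2+M_0M_\s^2 .
\end{equation}

\step{Step 4: The weighted Morawetz estimate.} Apply \eqref{mor} to $L_s\de_hu$ with $f=y^{2\be}$ and $g=\sqrt{2\be}\,y^\be$. Integrate against $d\mu(h)$ and a cutoff that equals $1$ on $J_1$ and is supported in $J_2$. The first term on the right of \eqref{mor} is controlled by \eqref{horiz}, and the last by \eqref{e2}. The terms containing $\chi'$ are $O(E^2)$. Up to an error $O(Y^2)$, the remaining term is a multiple of the $Z^0$ norm of $\p_zL_su$, squared. Therefore
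\[
\|\p_zL_su\|_{Z^0(J_1)}^2\les E^2+Y^2+M_0M_\s^2 .
\]
The symbols of $y\nabla_xL_s$, $\p_zL_s$ and $\BH$ have no common zero. Apply the resulting elliptic estimate to $\de_hu$ on each ball, and use \eqref{horiz} and \eqref{e3}. We obtain
\begin{equation}\label{Zbound}
\|u\|_{Z^{s+1}([0,T])}^2\les E^2+Y^2+M_0M_\s^2 .
\end{equation}

\step{Step 5: The lower order term.} Write $u=(u-K_r^2u)+K_r^2u$. By Lemma~\ref{l:kato} and \eqref{e3},
\[
Y\les rM_\s+C_r\|K_ru\|_{Z^0(J_6)}\les rM_\s+C_r(E+M_0^2).
\]
Combining this with \eqref{energy} and \eqref{Zbound}, and using $M_0\les M_\s$, we find
\[
M_\s^2\les C_r\|u[0]\|_{\HH^\s}^2+(r^2+C_rM_0)M_\s^2 .
\]
The quantity $M_\s$ is finite because $u$ is smooth with compact spatial support. Choose $r$ small, and then $\eps_4$ small.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main1} and~\ref{t:main}]
By time reversal we consider only $t\ge0$. Corollary~\ref{c:unit} and \eqref{Z1} give $M_0([0,1])\les\eps$. They also show that if $M_0([0,T])\le C_0\eps$, then $u$ extends smoothly with $M_0([0,T+1])\les C_0\eps$. For small $\eps_0$ this is at most $\eps_4$, and Proposition~\ref{p:ap} restores the bound $C_0\eps$. By induction, $u$ is global and (1) holds. Uniqueness of smooth solutions is classical.

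Let $\mathcal U(t)$ be the free propagator, which is uniformly bounded on each $\HH^s$. By \eqref{e3}, $\BH K_ru\in L^1L^2$. So $\mathcal U(-t)(K_ru)[t]$ converges in $H^1\times L^2$ for each $r$. The equation and the energy bound show that $\p_t^2u$ is bounded in $H^{-1}+L^1\subset H^{-2}$. Hence
\[
\sup_t\|(u-K_ru)[t]\|_{H^{-2}\times H^{-3}}\les r .
\]
It follows that $\mathcal U(-t)u[t]$ converges in $H^{-2}\times H^{-3}$. It is bounded in $\HH^{\be/2}$, so (2) follows by interpolation.

By (1) and \eqref{Z2}, $\|u\|_{L^2(B_p)}\to0$ uniformly as $t_p\to\infty$. The bound in $\HH^{\be/2}$ makes $u$ uniformly H\"older continuous in space, and $u$ is Lipschitz in time with values in $L^2$. This gives (3).
\end{proof}

\section{Proof of Theorem~\ref{t:large}}\label{s:large}

Let $K$ be the Killing field of the target $\Hp^2$ that generates rotations about $u_\infty$, so that $|K(u)|=\sinh\psi$. For a wave map, the Killing equation gives $\nabla^\al\langle K(u),\p_\al u\rangle=0$. By finite speed of propagation, the charge and the energy
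\[
\mathfrak q=\int_{\Hp^d}\langle K(u),\p_tu\rangle,\qquad\mathcal E=\frac12\int_{\Hp^d}|\p_tu|^2+|\nabla u|^2
\]
are conserved.

Fix a nonzero $\phi\in C_c^\infty(\Hp^d)$ with $\phi\ge0$, and a unit vector $\mathbf e$ at $u_\infty$. For $\Lambda>0$ take
\[
u_0=\exp_{u_\infty}(\Lambda\phi\,\mathbf e),\qquad u_1=\omega K(u_0),\qquad\omega=\frac{\Lambda\|\nabla\phi\|_{L^2}}{\|\sinh\Lambda\phi\|_{L^2}} .
\]
Then $\mathcal E=\Lambda^2\|\nabla\phi\|_{L^2}^2$, and
\[
\kappa:=\frac{\rho\,\mathfrak q}{\mathcal E}=\frac{\rho\,\|\sinh\Lambda\phi\|_{L^2}}{\Lambda\|\nabla\phi\|_{L^2}}\longrightarrow\infty\qquad\text{as }\Lambda\to\infty .
\]
Choose $\Lambda$ so that $\kappa\ge\sinh M/M$. Note that then $\kappa>1$.

At any time, Cauchy--Schwarz, the spectral gap and $|\nabla\psi|\le|\nabla u|$ give
\[
\mathfrak q\le\|\sinh\psi\|_{L^2}\|\p_tu\|_{L^2},\qquad\|\psi\|_{L^2}\|\p_tu\|_{L^2}\le\rho^{-1}\|\nabla u\|_{L^2}\|\p_tu\|_{L^2}\le\rho^{-1}\mathcal E .
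\]
Hence $\|\sinh\psi\|_{L^2}\ge\kappa\|\psi\|_{L^2}>0$. Since $\sinh r/r$ is increasing, $\|\psi(t)\|_{L^\infty}\ge M$.

Now let $d=2$. The same inequalities give
\[
\int(\sinh^2\psi-\psi^2)\ge(1-\kappa^{-2})\frac{\mathfrak q^2}{2\mathcal E}>0 .
\]
On the other hand, $\|\psi\|_{L^r}\les\sqrt r\,\|\nabla\psi\|_{L^2}$ for $r\ge2$, by Trudinger's inequality on unit balls and the spectral gap. Expanding the exponential, we get
\[
\int(\sinh^2\psi-\psi^2)\le\int\psi^4e^{2\psi}\le\|\psi\|_{L^4}^2\Big(\int\psi^4e^{4\psi}\Big)^{1/2}\le C(\mathcal E)\|\psi\|_{L^4}^2 .
\]
So $\|\psi(t)\|_{L^4}$ is bounded below, independently of $t$. \qed

\end{document}
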